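\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\L}{\mathcal{L}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\tr}{\mathrm{Tr}}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{lemma}{Lemma}[section]

\title{\textbf{The Exact Sample Threshold for Training\\ Overparameterized Quadratic Neural Networks}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a shallow network with quadratic activations, trained by gradient flow on $n$ Gaussian samples in dimension $d$ that are labeled by a teacher with a fixed number $r$ of neurons. We show that exact recovery has a sharp transition at $n=\delta_r d$, where $\delta_r$ is given by three scalar equations. Once the width of the student exceeds a constant independent of $d$, the flow recovers the teacher from almost every initialization above this threshold, and from almost none below it.

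The same constant is the exact phase transition of the PhaseLift feasibility program for real phase retrieval ($r=1$) and for rank-$r$ matrices. We prove that $3.2<\delta_1<3.5$, that $\delta_r>2r$, and that $\delta_r/r\to3$. In particular, the previously proposed threshold $(r+1)d$ is too small for every $r$.
\end{abstract}

\section{Introduction}
Adding neurons makes a network easier to optimize, but it also enlarges the set of predictors that fit the data. Two quantities therefore decide whether training succeeds: the width that removes bad local minimizers, and the number of samples that removes bad global ones.

Quadratic activations provide a model in which one can hope to compute both. With infinitely many samples, \citet{martin} proved that gradient flow recovers the teacher whenever the student is at least as wide, and they left the case of a finite dataset open. There, the order of magnitude of the required sample size is known. To our knowledge its exact value is not, even for a teacher with one neuron, where the question amounts to locating the phase transition of a classical convex relaxation of phase retrieval. This paper determines that value for every fixed teacher width.

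\subsection{Contributions}
We work with the unregularized square loss on $n$ Gaussian samples, with $n/d\to\delta$.
\begin{itemize}
\item In Section~\ref{sec:eq} we define a constant $\delta_r$ by a variational problem in two scalar random variables, and reduce it to self-consistent equations.
\item In Section~\ref{sec:flow} we show that $\delta_r$ is the exact recovery threshold of the gradient flow, for all student widths larger than a constant.
\item In Section~\ref{sec:hd} we describe the positive semidefinite matrices that interpolate the data. Above $\delta_r$ the teacher is the only one, and it is stable. Below $\delta_r$ there are interpolators of bounded rank whose error does not vanish.
\end{itemize}

\subsection{Related Works}
\paragraph{Shallow neural networks with quadratic activations.}
Students with $m\ge d$ neurons have no spurious local minimizers \citep{du}. For such students, \citet{mannelli} state that the recovery threshold is $2d$ when $r=1$, and argue heuristically that it is $(r+1)d$ in general. Our results contradict both values. A short argument for $r=1$ is given at the end of Section~\ref{sec:hd}. The closest guarantee for narrow students is due to \citet{mcrae}: the landscape is benign when $n\ge Crd$, for an unspecified constant $C$, and $m$ is of order $r\log d$. We use his strategy of passing from a dual certificate to the landscape. We reach the exact constant, remove the logarithm, and prove the converse. For a student with one neuron, see the Kac--Rice study of \citet{bonnaire}.

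\paragraph{Phase retrieval.}
PhaseLift was analyzed by \citet{csv}. \citet{demanet} and \citet{candesli} showed that trace minimization can be dropped, and the latter that $Cd$ samples make the teacher the only feasible point. Exact thresholds are known for the linear program PhaseMax \citep{dhifallah}. With sensing matrices that have Gaussian entries, trace minimization needs $3rd$ measurements at low rank \citep{dgm}, and \citet{abbasi} gave a universality argument for the same value with rank-one measurements. For the feasibility program, we find the constant $3$ in the limit $r\to\infty$ but not at $r=1$.

\paragraph{High-dimensional limits.}
Recent sharp results concern the regime $n\asymp d^2$, where $xx^T-I_d$ can be replaced by a Gaussian matrix. They cover Bayes-optimal learning \citep{maillard,xu}, message passing \citep{nguyen} and ellipsoid fitting \citep{misiakiewicz,koehler}. In that regime \citet{martin2} predict recovery thresholds for gradient flow by non-rigorous methods. This replacement is not available when $n\asymp rd$. We rely instead on approximate message passing started at its fixed point \citep{bolthausen,donohomontanari}, and on the idea of \citet{celentano} of applying a Gaussian comparison inequality conditionally on the iterates. Viewing the solution of a semidefinite program as a low-rank part plus a diffuse part is inspired by the statistical physics analysis of \citet{jmr}.

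\section{Setting}
\subsection{Notations}
We write $\|\cdot\|$ for the Euclidean and operator norms and $\|\cdot\|_F$ for the Frobenius norm. For $v\in\R^n$ we set $\av{v}=\frac1n\sum_iv_i$, and operations on such vectors are entrywise. The quadratic Wasserstein distance is $\mathsf W_2$. An event holds with high probability (w.h.p.) if its probability tends to one as $d\to\infty$. A second-order critical point has zero gradient and positive semidefinite Hessian. Unless stated otherwise, $c$ and $C$ are positive constants that depend only on the parameters $r,\mu,\delta$ below.

\subsection{Model}
The inputs $x_1,\dots,x_n$ are independent with law $\N(0,I_d)$, and form the rows of $X\in\R^{n\times d}$. The teacher $W^*\in\R^{d\times r}$ produces the labels $y_i=x_i^TZ^*x_i$, with $Z^*=W^*W^{*T}$. The student $W\in\R^{d\times m}$ has residuals $e_i=\|W^Tx_i\|^2-y_i$. Its empirical loss and gradient flow are
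\begin{equation}\label{eq:flow}
\L_n(W)=\frac14\av{e^2},\qquad \dot W=-\nabla\L_n(W)=-S(e)W,\qquad\text{where}\quad S(\lambda)=\frac1n\sum_{i=1}^n\lambda_ix_ix_i^T .
\end{equation}

\begin{assumption}\label{ass}
The integer $r$ and the number $\mu>0$ are fixed. The matrix $Z^*$ is deterministic and has $r$ non-zero eigenvalues, all in $[\mu,1]$. As $d\to\infty$, we have $n/d\to\delta\in(r,\infty)$.
\end{assumption}

This is assumed throughout. The condition $\delta>r$ says that there are more samples than teacher parameters. Since $\L_n$ is a coercive polynomial, every trajectory converges to a critical point $W_\infty$ by the \L ojasiewicz theorem \citep[see][]{absil}.

By rotational invariance we take the range of $Z^*$ to be spanned by the first $r$ coordinates. We denote by $P^*$ the projection on them, and set $P^\perp=I_d-P^*$. Let $g_i\in\R^r$ be the first $r$ coordinates of $x_i$, let $G$ be the matrix with rows $g_i$, and let $\rho_i=\|g_i\|$. Finally, $\T$ is the space of symmetric matrices $H$ with $P^\perp HP^\perp=0$.

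\section{Self-Consistent Equations for the Threshold}\label{sec:eq}
Let $\rho$ be the norm of a standard Gaussian vector of $\R^r$, and let $\xi\sim\N(0,1)$ be independent of it. We define $\delta_r$ by
\begin{equation}\label{eq:def}
\frac r{\delta_r}=\sup_p\ \min\left\{r\Big(1-\E\frac\rho p\Big),\ \frac{(\E\,p\xi)_+^2}{\E(p-\rho)^2}\right\},
\end{equation}
where $p\ne\rho$ ranges over the positive square-integrable functions of $(\rho,\xi)$ with $\E\rho p=r$.

\begin{proposition}\label{prop:eq}
There are $\alpha\in\R$ and $\beta,\sigma>0$ such that the supremum in \eqref{eq:def} is attained at the positive root $p$ of
\begin{equation}\label{eq:cubic}
p-\frac{\beta\rho}{p^2}=b,\qquad b=\alpha\rho+\sigma\xi .
\end{equation}
Set $\tau=\rho/p$, $w=p-\rho$, $\eta=\beta\rho/p^2$ and $\kappa=\partial p/\partial b=p/(p+2\eta)$. Then
\begin{equation}\label{eq:self}
\E\rho p=r,\qquad \E\tau=\E\tau^2=1-\frac1{\delta_r},\qquad \E\kappa=\frac r{\delta_r},\qquad \E w^2=\frac{\sigma^2r}{\delta_r}.
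\end{equation}
\end{proposition}

Thus $(\alpha,\beta,\sigma)$ solves the three equations $\E\rho p=r$, $\E\tau=\E\tau^2$ and $\E\kappa=r(1-\E\tau)$. The variational form gives explicit bounds.

\begin{proposition}\label{prop:val}
We have $\delta_r>2r$ for all $r$, $\delta_r/r\to3$ as $r\to\infty$, and $3.2<\delta_1<3.5$.
\end{proposition}

These propositions are proven in Appendices~\ref{app:eq} and~\ref{app:val}. We need one more property of the solution, proven in Appendix~\ref{app:stab}. It will rule out an isolated negative eigenvalue.

\begin{lemma}\label{lem:stab}
For every $r\ge1$ there is $\gamma\in\R$ such that $\E[(1-\tau)(\xi+\gamma\rho)^2]\ge1/\delta_r$.
\end{lemma}

\section{Convergence of the Gradient Flow}\label{sec:flow}
Our main result is a zero-one law for the flow.

\begin{theorem}\label{thm}
Let $\delta\ne\delta_r$. There are $m_0$ and $c>0$, depending only on $r,\mu,\delta$, such that w.h.p.\ the following holds simultaneously for all $m\ge m_0$.
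\begin{itemize}
\item If $\delta>\delta_r$, every second-order critical point of $\L_n$ satisfies $WW^T=Z^*$. For Lebesgue-almost every initialization, $W_\infty W_\infty^T=Z^*$.
\item If $\delta<\delta_r$, there is $W$ with $\L_n(W)=0$ and $\|WW^T-Z^*\|_F\ge c$. For Lebesgue-almost every initialization, $W_\infty W_\infty^T\ne Z^*$.
\end{itemize}
\end{theorem}

The threshold does not depend on the eigenvalues of the teacher or on the scale of the initialization. It is also the same for a student of large constant width and for one with $m\ge d$ neurons.

The proof is in Appendix~\ref{app:thm} and rests on the next section. Below the threshold the teacher is still a global minimizer, so the usual argument about strict saddles does not show that the flow misses it. We apply that argument after a change to polar coordinates around the teacher.

\section{Interpolators in High Dimensions}\label{sec:hd}
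The PhaseLift feasibility program asks for $Z\succeq0$ with $x_i^TZx_i=y_i$ for all $i$. Its solution is unique if, besides injectivity of the measurements on $\T$, some $S(\lambda)$ vanishes on the range of the teacher and is positive definite on its complement. Such a $\lambda$ is called a certificate. The next two results locate the phase transition of this program at $\delta_r$.

\begin{proposition}\label{prop:up}
If $\delta>\delta_r$, then w.h.p.\ there is $\lambda\in[-C,C]^n$ with $S(\lambda)P^*=0$ and $S(\lambda)\succeq cP^\perp$. Moreover, for all $Z\succeq0$,
\begin{equation}\label{eq:iso}
\|Z-Z^*\|_F\le\frac Cn\sum_{i=1}^n\big|x_i^TZx_i-y_i\big| .
\end{equation}
\end{proposition}

\begin{proposition}\label{prop:down}
If $\delta<\delta_r$, then w.h.p.:
\begin{enumerate}
\item for every $\lambda\neq0$ with $S(\lambda)P^*=0$, the matrix $S(\lambda)$ has at least $cd$ negative eigenvalues;
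\item there is $Z\succeq0$ of rank at most $C$, with $x_i^TZx_i=y_i$ for all $i$ and $\|Z-Z^*\|_F\ge c$.
\end{enumerate}
\end{proposition}

The proofs are in Appendices~\ref{app:up} and~\ref{app:down}. To see where \eqref{eq:def} comes from, think of $p/\rho-1$ as a typical entry of $\lambda$. The first term in the minimum expresses that the bulk of the spectrum of $S(\lambda)$ is positive. This bulk depends only on the empirical law of $\lambda$, even if $\lambda$ is chosen after seeing the data. The second term expresses that the roughly $rd$ linear equations $S(\lambda)P^*=0$ can be solved. Solving them correlates $\lambda$ with the data, which could create a negative eigenvalue outside the bulk. Lemma~\ref{lem:stab} shows that it does not.

The failure of the value $2d$ can be seen more directly. Take $r=1$ and apply Lemma~\ref{lem:fit} to the last $d-1$ coordinates of the inputs, with $a_i=|g_i|$. Since $(\E|g|)^2=2/\pi$, this gives an interpolator \emph{orthogonal} to the teacher for all $\delta<\pi/(\pi-2)\approx2.75$.

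\section{Conclusion and Further Work}
We determined the exact number of samples with which gradient flow on an overparameterized quadratic network recovers a teacher of fixed width, and showed that a constant width is enough to reach it.

\textbf{Further work.} Our results leave several questions open:
\begin{itemize}
\item The width $m_0$ is not explicit and may diverge as $\delta\to\delta_r$. We do not determine the threshold at a given small width.
\item Below the threshold, we show that the flow misses the teacher and that some interpolators have error of order one. We do not bound from below, uniformly in $d$, the error of the point that the flow selects.
\item Weight decay, which corresponds to trace minimization, and complex inputs are not treated here.
\end{itemize}

\appendix

\section{Useful Lemmas}
For $\lambda>-1$ and real $u,v,\tau'$, completing the square gives
\begin{equation}\label{eq:square}
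\lambda(u+v)^2+v^2\ge\frac{\lambda}{1+\lambda}u^2,\qquad\text{and in particular}\qquad \frac\lambda{1+\lambda}\le(1-\tau')^2+\lambda\tau'^2 .
\end{equation}

\begin{lemma}\label{lem:X}
There are $\epsilon_0,c_0>0$ such that w.h.p.:
\begin{enumerate}
\item $\|X\|\le C\sqrt n$, and $\|X^TM\|_F\ge\frac12\sqrt d\,\|M\|_F$ for every matrix $M$ with at most $\epsilon_0n$ non-zero rows;
\item if $X^TM=0$ and $|e_i|$ is the norm of row $i$ of $M$, then $\av{|e|}\ge c_0\av{e^2}^{1/2}$;
\item if $\delta>2r$, then $\frac1n\sum_i|x_i^THx_i|\ge c\|H\|_F$ for all $H\in\T$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first point follows from the usual bounds on singular values of Gaussian matrices and a union bound over sets of rows. For the second, let $I$ index the $\lfloor\epsilon_0n\rfloor$ largest rows. The first point gives $\|M_I\|_F\le C\|M_{I^c}\|_F$, while $\|M_{I^c}\|_F^2\le(\sum_i|e_i|)^2/|I|$.

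For the third, fix $\epsilon$ with $(1-\epsilon)\delta>2r$. If $\|H\|_F=1$, then $\P(|x^THx|\le u)\le C\sqrt u$ \citep{carbery}. The average is therefore below $\epsilon u$ with probability at most $2^n(C\sqrt u)^{(1-\epsilon)n}$. By the first point it is a $C$-Lipschitz function of $H\in\T$, because $H$ has rank at most $2r$. For small $u$, a union bound over a net of size $(C/\epsilon u)^{rd}$ concludes.
\end{proof}

The next two lemmas are proven in Appendices~\ref{app:gordon} and~\ref{app:index}.

\begin{lemma}\label{lem:gordon}
Fix $K$. Let $\lambda\in[-1+1/K,K]^n$ and $T=\lambda/(1+\lambda)$. Let $\mathcal H,\mathcal U\subset\R^n$ be subspaces of dimension at most $K$, and let $\Pi$ project on $\mathcal U^\perp$. Let $\tilde A\in\R^{n\times d}$ be standard Gaussian and independent of these. Then w.h.p., for all $h\in\mathcal H$, $D\in\mathcal U$ and $v\in\R^d$,
\[
\av{\lambda(h+D+\Pi\tilde Av)^2}\ge\av{Th^2}-\av{D^2}+\Big(\av T-\frac1\delta\Big)\|v\|^2-o(1)\big(\av{h^2}+\av{D^2}+\|v\|^2\big).
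\]
\end{lemma}

\begin{lemma}\label{lem:index}
Let $\mathsf a,\mathsf b$ be positive square-integrable random variables with $(\E\sqrt{\mathsf{ab}})^2>(1-1/\delta)\E\,\mathsf{ab}$. There is $\epsilon>0$ such that w.h.p.\ the following holds for all $a\in(0,\infty)^n$ and $b,e\in\R^n$. If the empirical law of $(a_i,b_i)$ is within $\mathsf W_2$-distance $\epsilon$ of the law of $(\mathsf a,\mathsf b)$, and
\[
\av{|e|}\ge c_0\av{e^2}^{1/2}>0,\qquad\av{eb}\le0,
\]
then $S(e/a)$ has at least $\epsilon d$ negative eigenvalues.
\end{lemma}

\begin{lemma}\label{lem:fit}
Let $\mathsf a$ be positive and square-integrable, with $(\E\mathsf a)^2>(1-1/\delta)\E\mathsf a^2$. There are $\epsilon>0$ and $m'$ such that w.h.p., for every $a\in(0,\infty)^n$ whose empirical law is within $\mathsf W_2$-distance $\epsilon$ of that of $\mathsf a$, some $U\in\R^{d\times m'}$ satisfies $\|U^Tx_i\|=a_i$ for all $i$.
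\end{lemma}
\begin{proof}
Let $U$ minimize $\sum_i(\|u_i\|-a_i)^2$, where $u_i=U^Tx_i$. No $u_i$ vanishes: otherwise, for $V^Tx_i\neq0$, the one-sided derivatives along $V$ and $-V$ would have a negative sum. Suppose that $e_i=\|u_i\|-a_i$ is not identically zero. Stationarity reads $\sum_ie_ix_iu_i^T/\|u_i\|=0$, so Lemma~\ref{lem:X}(2) applies to $e$. Pairing with $U$ gives $\sum_ie_i\|u_i\|=0$, that is $\av{ea}=-\av{e^2}$.

For every $V$ satisfying the $n$ constraints $u_i\cdot V^Tx_i=0$, the second-order condition and the inequality $e_i/\|u_i\|\le e_i/a_i$ give $\tr(V^TS(e/a)V)\ge0$. Hence $S(e/a)$ has at most $n/m'$ negative eigenvalues. For large $m'$ this contradicts Lemma~\ref{lem:index} with $\mathsf b=\mathsf a$.
\end{proof}

We now define the iteration used on both sides of the threshold. For $g,\zeta\in\R^r$, put $\hat g=g/\|g\|$ and $\omega(g,\zeta)=w\hat g$, where $w$ is evaluated at $\rho=\|g\|$ and $\sigma\xi=\hat g\cdot\zeta$. Let $d'=\lfloor n/\delta_r\rfloor$, and let $A\in\R^{n\times d'}$ be standard Gaussian and independent of $G$. Start from $\Omega^{-1}=0$ and an independent $V^0\in\R^{d'\times r}$ with i.i.d.\ $\N(0,\sigma^2/d')$ entries. Applying $\omega$ row by row, set
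\begin{equation}\label{eq:amp}
\Xi^k=AV^k+\Omega^{k-1},\qquad\Omega^k=\omega(G,\Xi^k),\qquad V^{k+1}=V^k-\frac1{d'}A^T\Omega^k .
\end{equation}

\begin{lemma}\label{lem:amp}
There are $0=\phi_0<\phi_1<\cdots$ tending to $1$ with the following property. Put $q_{jj}=\sigma^2$ and $q_{jl}=\sigma^2\phi_{\min(j,l)}$ for $j\ne l$. For each fixed $k$, the empirical law of the rows of $(G,\Xi^0,\dots,\Xi^k)$ converges in $\mathsf W_2$, in probability, to that of a centered Gaussian vector $(g,\zeta^0,\dots,\zeta^k)$. Here $g$ is independent of the $\zeta^j$, and $\E\zeta^j\zeta^{lT}=q_{jl}I_r$. Moreover, in probability,
\[
V^{jT}V^l\to q_{jl}I_r,\qquad\frac1n\Omega^{jT}\Omega^l\to\frac{q_{j+1,l+1}}{\delta_r}I_r .
\]
\end{lemma}
\begin{proof}
The map $\omega$ has linear growth, is continuous off $\{g=0\}$, and is $1$-Lipschitz in $\zeta$. For $\zeta\sim\N(0,\sigma^2I_r)$, equation \eqref{eq:self} gives $\delta_r\E\,\partial_\zeta\omega=\delta_r\E\kappa\hat g\hat g^T=I_r$ and $\delta_r\E\omega\omega^T=\sigma^2I_r$. Thus \eqref{eq:amp} is an approximate message passing iteration with the correct memory terms and constant variance. The state evolution theorem (\citealp{bayati}; \citealp{gerbelot} for matrix iterates and row-dependent Lipschitz maps) states that the above limits hold, with $q_{0l}=0$ for $l>0$ and
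\[
q_{j+1,l+1}I_r=\delta_r\E\,\omega(g,\zeta^j)\omega(g,\zeta^l)^T .
\]
The right side is a multiple of $I_r$ by rotational invariance. Therefore $\phi_{j+1}=F(\phi_j)$, where $F(\phi)=\E[w(\rho,\xi)w(\rho,\xi')]/\E w^2$ and $\xi,\xi'$ have correlation $\phi$. By the Hermite expansion, $F$ is non-negative, increasing and convex on $[0,1]$. It satisfies $F(1)=1$ and $F'(1)=\E\kappa^2/\E\kappa<1$. So $\phi<F(\phi)<1$ on $[0,1)$, and $\phi_j$ increases to $1$.
\end{proof}

The matrix $(q_{jl})_{j,l\le k}$ is positive definite, being the sum of $\sigma^2(\phi_{\min(j,l)})\succeq0$ and a positive diagonal. The lemma also shows that the limits of
\begin{equation}\label{eq:cauchy}
n^{-1}\|A^T\Omega^k\|_F\qquad\text{and}\qquad n^{-1/2}\|\Omega^k-\Omega^{k-1}\|_F
\end{equation}
tend to zero as $k\to\infty$.

\section{Proofs of the Main Results}
\subsection{Proof of Proposition~\ref{prop:eq}}\label{app:eq}
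Let $\ell$ be the supremum in \eqref{eq:def}. Taking $p\propto1+\epsilon\,\mathrm{sign}\,\xi$ shows that $\ell>0$. By Cauchy--Schwarz, $(\E\rho)^2\le r\E[\rho/p]$, with equality only for constant $p$. Since $(\E\rho)^2>r-\frac12$ \citep{watson}, we get
\begin{equation}\label{eq:half}
\ell<1/2 .
\end{equation}
A maximizing sequence is bounded in $L^2$. Otherwise a weak limit of $p/\|p\|_{L^2}$ would be non-negative and orthogonal to $\rho$, hence zero, and the second term of \eqref{eq:def} would tend to zero. Consider the concave, weakly upper semicontinuous functions
\[
f_1(p)=r\big(1-\E[\rho/p]\big)-\ell,\qquad f_2(p)=\E p\xi-\sqrt\ell\,\|p-\rho\|_{L^2}.
\]
Both are non-negative at a weak limit $p$ of the maximizing sequence. In particular $p>0$, $p\ne\rho$, and $p$ is a maximizer.

On the convex set $\{p>0,\ \E\rho p=r,\ \E[\rho/p]<\infty\}$, the two functions are never both positive. By separation, $(1-\nu)f_1+\nu f_2\le0$ there for some $\nu\in[0,1]$. If $\nu=0$, then $p$ maximizes $f_1$, so it is constant and $f_2(p)<0$, a contradiction. The case $\nu=1$ is also impossible: by \eqref{eq:half}, $f_2$ is positive at $\rho+\epsilon\xi\mathbf 1_{|\xi|\le K,\,\rho\ge1/K}$ for large $K$ and small $\epsilon$. Hence $f_1(p)=f_2(p)=0$, and $p$ maximizes the combination.

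Differentiating along bounded perturbations that are orthogonal to $\rho$ and supported on $\{p\ge1/K\}$ gives \eqref{eq:cubic}, with $\beta>0$ and $\sigma=\|w\|_{L^2}/\sqrt\ell$. The equality $f_1(p)=0$ is $\E\tau=1-1/\delta_r$. The equality $f_2(p)=0$ is $\E w\xi=\sigma\ell$, so that $\E\kappa=\ell$ by Gaussian integration by parts. Finally, multiply \eqref{eq:cubic} by $w$ and average. Since $\E w\rho=0$ and $\E w^2=\sigma\E w\xi$, we obtain $0=\E w\eta=\beta\E(\tau-\tau^2)$.

\subsection{Proof of Proposition~\ref{prop:val}}\label{app:val}
The bound $\delta_r>2r$ is \eqref{eq:half}. Upper bounds on $\delta_r$ come from trial functions in \eqref{eq:def}. For lower bounds, let $\tau'\ge0$ be such that $\eta'=\tau'^2/\rho\in L^2$ and $\E\eta'\xi<0$. We claim that
\begin{equation}\label{eq:dual}
\frac r{\delta_r}\le\max\left\{r\Big(1-\frac{(\E\tau')^2}{\E\tau'^2}\Big),\ 1-\frac{(\E\eta'\xi)^2}{\E\eta'^2-(\E\rho\eta')^2/r}\right\}.
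\end{equation}
Suppose that $r/\delta_r$ exceeds the second term. Then the angles in $L^2$ from $\xi$ to $w$, and from $\xi$ to the component of $-\eta'$ orthogonal to $\rho$, add up to less than $\pi/2$. So $\E w\eta'<0$. Applying \eqref{eq:square} with $\lambda=w/\rho$ gives $1/\delta_r\le\E(1-u\tau')^2$ for every $u$. Optimizing over $u$ proves \eqref{eq:dual}.

For $r=1$, all moments below follow from $\E\rho^s=2^{s/2}\Gamma(\frac{s+1}2)/\sqrt\pi$. Take $\tau'=\sqrt\rho\,|1+0.43\rho-0.37\xi|$. Dropping the absolute value gives $\E\tau'>1.1919$. To four decimals,
\[
\E\tau'^2=\E\rho\eta'=2.0622,\qquad\E\eta'\xi=-0.9939,\qquad\E\eta'^2=5.6850 .
\]
Both terms of \eqref{eq:dual} are below $0.312$, so $\delta_1>3.2$. Next take $p\propto\rho^{1/6}e^{\xi/\sqrt{10}}$. To four decimals, $\E[\rho/p]=0.7117$, $(\E p\xi)^2=0.1272$ and $\E(p-\rho)^2=0.4442$. Both terms of \eqref{eq:def} exceed $0.286$, so $\delta_1<3.5$.

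For large $r$, take $p\propto\rho^{1/3}e^{\xi/(3\sqrt r)}$ and $\tau'=\rho/p$. Since $\log\E(\rho/\sqrt r)^s=s(s-2)/(4r)+O(r^{-2})$, all four terms in \eqref{eq:def} and \eqref{eq:dual} tend to $1/3$.

\subsection{Proof of Proposition~\ref{prop:up}}\label{app:up}
Here $d'>d$. Let $A$ consist of the last $d-r$ columns of $X$, followed by independent Gaussian columns, and run \eqref{eq:amp} for $k$ steps. Let $\lambda_K(g,\zeta)$ be $w/\rho$ clipped to $[-1+1/K,K]$, and $T_K=\lambda_K/(1+\lambda_K)$. By dominated convergence, $\rho\lambda_K\to w$ and $T_K\to1-\tau$ in $L^2$. Set $\lambda=\lambda_K(G,\Xi^k)$ and $T=\lambda/(1+\lambda)$. We write $\epsilon$ for errors that can be made arbitrarily small, w.h.p., by taking $K$ and $k$ large.

\paragraph{Teacher directions.}
The first $r$ columns of $S(\lambda)$ are within $\epsilon$ of $X^T\Omega^k/n$. We have $G^T\Omega^k/n\to(\E\rho w/r)I_r=0$, and the other rows are controlled by \eqref{eq:cauchy}. Hence
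\begin{equation}\label{eq:small}
\|S(\lambda)P^*\|_F\le\epsilon .
\end{equation}

\paragraph{Positivity.}
Let $P$ project on the span of the columns of $V^0,\dots,V^k$. Let $\mathcal U$ be the span of the columns of $\Omega^0,\dots,\Omega^{k-1}$, and let $\Pi$ project on $\mathcal U^\perp$. Condition on $G$ and on $V^j,\Xi^j$ for $j\le k$. This determines $\lambda$, and reveals only $AP$ and $(I-\Pi)A$. By \eqref{eq:amp}, $A^T\mathcal U$ lies in the range of $P$. The conditional law of $A$ is therefore that of $AP+\Pi\tilde A(I-P)$, with $\tilde A$ an independent copy.

Let $v\in\R^{d-r}\subset\R^{d'}$ be a unit vector, and write $Pv=\sum_jV^j\nu_j$ with $\nu_j\in\R^r$. The $\nu_j$ are bounded uniformly in $v$ and $d$, because $(q_{jl})$ is positive definite. We have
\[
APv=\sum_j\Xi^j\nu_j+D,\qquad D=-\sum_{j\ge1}\Omega^{j-1}\nu_j\in\mathcal U .
\]
Lemma~\ref{lem:amp}, together with $q_{0l}=0$ for $l>0$, gives $\av{D^2}\le\|Pv\|^2/\delta_r+o(1)$.

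Decompose $\sum_j\nu_j\cdot\zeta^j=\nu\cdot\zeta^k/\sigma+\zeta'$, with $\zeta'$ independent of $(g,\zeta^k)$. Then $\|\nu\|^2+\E\zeta'^2=\|Pv\|^2+o(1)$. Put $h=\sum_j\Xi^j\nu_j+\gamma G\nu$, with $\gamma$ from Lemma~\ref{lem:stab}. By rotational invariance in $\R^r$, and then by that lemma,
\[
\av{Th^2}\ge\frac{\|\nu\|^2}r\,\E\big[(1-\tau)\big((\xi+\gamma\rho)^2+r-1\big)\big]+\frac{\E\zeta'^2}{\delta_r}-\epsilon\ \ge\ \frac{\|Pv\|^2}{\delta_r}-\epsilon .
\]
The error from replacing $T_K$ by $1-\tau$ is uniform in $k$, by Cauchy--Schwarz.

The vector $\tilde v=(\gamma\nu,v)\in\R^d$ satisfies $X\tilde v=h+D+\Pi\tilde A(I-P)v$, and $(I-P)v$ ranges in a subspace of dimension at most $d$. Lemma~\ref{lem:gordon} yields, uniformly in $v$,
\[
\tilde v^TS(\lambda)\tilde v\ge\Big(\frac1{\delta_r}-\frac1\delta\Big)\|(I-P)v\|^2-\epsilon .
\]
The range of $P$ has bounded dimension and a rotationally invariant law in $\R^{d'}$. Hence $\|Pv\|^2\le\delta_r/\delta+o(1)$ for all unit $v\in\R^{d-r}$. By \eqref{eq:small}, replacing $\tilde v$ by $(0,v)$ costs only $\epsilon$. We conclude that $P^\perp S(\lambda)P^\perp\succeq cP^\perp$, with $c$ independent of $K$ and $k$.

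\paragraph{Exact correction.}
Since $\delta>2r$, Lemma~\ref{lem:X}(3) applies. With \eqref{eq:small} and the Hahn--Banach theorem, it gives $\lambda'\in[-C\epsilon,C\epsilon]^n$ such that $\tr(S(\lambda')H)=\tr(S(\lambda)H)$ for all $H\in\T$. Then $S(\lambda-\lambda')P^*=0$ and $\|S(\lambda')\|\le C\epsilon$. Thus $\lambda-\lambda'$ is the required certificate, which we rename $\lambda$.

Finally, let $Z\succeq0$, $e_i=x_i^TZx_i-y_i$, $Y=P^\perp ZP^\perp$ and $H=Z-Z^*-Y\in\T$. The certificate gives $c\,\tr Y\le\av{\lambda e}\le C\av{|e|}$. Lemma~\ref{lem:X} gives $c\|H\|_F\le\av{|e|}+C\,\tr Y$. This proves \eqref{eq:iso}.

\subsection{Proof of Proposition~\ref{prop:down}}\label{app:down}
Now $d'\le d-r$. Let $A$ consist of columns $r+1,\dots,r+d'$ of $X$, and view $V^k$ as a $d\times r$ matrix supported on the corresponding rows. Let $J$ consist of the first $r$ columns of $I_d$. Set $Q=(1-\alpha)J-V^k$ and $h_i=Q^Tx_i$. By \eqref{eq:amp} and \eqref{eq:cauchy}, for large $k$ the empirical law of $(g_i,h_i)$ is w.h.p.\ arbitrarily close in $\mathsf W_2$ to that of $(g,h)$, where $h=(1-\alpha)g-\zeta+\omega(g,\zeta)$. By \eqref{eq:cubic} and \eqref{eq:self},
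\begin{equation}\label{eq:slack}
\hat g\cdot h=\eta>0,\qquad\frac{(\E\sqrt{\rho\eta})^2}{\E\rho\eta}=\frac{(\E\tau)^2}{\E\tau^2}=1-\frac1{\delta_r}>1-\frac1\delta .
\end{equation}

\paragraph{First claim.}
Suppose that $\lambda\ne0$ and $S(\lambda)P^*=0$. The matrix $M$ with rows $\lambda_ig_i$ satisfies $X^TM=0$, so Lemma~\ref{lem:X}(2) applies to $e_i=\lambda_i\rho_i$. With $b_i=\hat g_i\cdot h_i$, we have $\av{eb}=\tr(M^TXQ)/n=0$. Lemma~\ref{lem:index} with $a_i=\rho_i$ and $(\mathsf a,\mathsf b)=(\rho,\eta)$ concludes.

\paragraph{Second claim.}
It suffices to treat $Z^*=P^*$. Indeed, if $Z$ is a solution in that case, then $\mu Z+(Z^*-\mu P^*)$ is one in general. We first construct $W_1\in\R^{d\times r}$ with $\|W_1^Tx_i\|<\rho_i$ for all $i$, and then fit what remains of the labels.

For $s>0$, let $B_i$ be the closed ball with center $g_i/s$ and radius $\rho_i/s$. The margin $\rho/s-\|g/s-h\|$ is at least $-\|h\|$, and tends to $\eta$ as $s\to0$. Fix $u>0$ with $\P(\eta\le2u)<\epsilon_0/4$, and set
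\[
f(D)=\frac1n\sum_i\mathrm{dist}(h_i+D^Tx_i,B_i)^2 .
\]
For $s$ small and then $k$ large, $f(0)$ is as small as we wish, and at most $\epsilon_0n/2$ of the $h_i$ have margin below $u$. As long as $\|D\|_F\le cu$, at most $\epsilon_0n$ terms of $f$ are then non-zero, and Lemma~\ref{lem:X}(1) gives $\|\nabla f\|_F\ge c\sqrt f$. The gradient flow of $f$ from $0$ therefore converges to a zero $D$ of $f$, with $\|D\|_F\le C\sqrt{f(0)}$.

The matrix $W_1=J-s(Q+D)$ satisfies $\|W_1^Tx_i\|\le\rho_i$ for all $i$. We make these inequalities strict by scaling $W_1$ by a factor arbitrarily close to one. Define $a_i>0$ by $2sa_i^2=\rho_i^2-\|W_1^Tx_i\|^2$. The average of $|a_i^2-g_i\cdot h_i|$ is arbitrarily small, so the empirical law of $a$ is close in $\mathsf W_2$ to that of $\sqrt{\rho\eta}$. By \eqref{eq:slack} and Lemma~\ref{lem:fit}, there is $U$ of bounded width with $\|U^Tx_i\|=a_i$. Then $Z=W_1W_1^T+2sUU^T$ interpolates the data. Since $Z\succeq W_1W_1^T$ and $\|P^\perp W_1\|_F\ge s\sigma/2$, we have $\|Z-P^*\|_F\ge c$.

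\subsection{Proof of Theorem~\ref{thm}}\label{app:thm}
We use a standard consequence of the center-stable manifold theorem \citep[see][]{lee}. For a $C^1$ flow, the set of points whose orbit converges to some equilibrium having an eigenvalue with positive real part is Lebesgue-null.

\subsubsection{Above the threshold}
By this fact, it is enough to treat second-order critical points. Let $W$ be one, and set $u_i=W^Tx_i$. Then $S(e)W=0$ and, for all $V\in\R^{d\times m}$,
\begin{equation}\label{eq:hess}
\frac1n\sum_i\Big(e_i\|V^Tx_i\|^2+2(u_i\cdot V^Tx_i)^2\Big)\ge0 .
\end{equation}
Let $E$ be the projection of $W^*$ on the orthogonal complement of the range of $W$. Stationarity and \eqref{eq:iso} give
\begin{equation}\label{eq:E}
\av{e^2}=-\av{ey}=-\tr(E^TS(e)E),\qquad\|E\|_F^2\le\frac1\mu\|WW^T-Z^*\|_F^2\le C\av{e^2}.
\end{equation}
In particular $\av{e^2}\le\av{y^2}\le C$. For a large constant $K$, the set $I=\{i:y_i+|e_i|>K\}$ thus has at most $\epsilon_0n$ elements. By Lemma~\ref{lem:X}, the submatrix $X_I$ has a right inverse $X_I^\dagger$ of norm at most $2/\sqrt d$.

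We choose test directions that make the second term of \eqref{eq:hess} vanish on $I$. Let $v$ be a column of $E$, and let $a=Xv$. Let $f_1,\dots,f_m$ be the canonical basis of $\R^m$, and let $\theta_i$ be a unit vector with $u_i=\|u_i\|\theta_i$. Set $V_j=vf_j^T-N_j$, where $N_j=X_I^\dagger M_j$ and $M_j$ has rows $a_i\theta_{ij}\theta_i^T$ for $i\in I$.

For $i\in I$ we have $V_j^Tx_i=a_i(f_j-\theta_{ij}\theta_i)$, which is orthogonal to $u_i$. Summed over $j$, such an index contributes $(m-1)e_ia_i^2$ to \eqref{eq:hess}. For $i\notin I$ we have $|e_i|,\|u_i\|^2\le K$, and the contribution is at most
\[
(m-1)e_ia_i^2+CK\Big(a_i^2+\Big(x_i\cdot\sum_jN_jf_j\Big)^2+\sum_j\|N_j^Tx_i\|^2\Big).
\]
Now $\sum_jN_jf_j=X_I^\dagger a_I$ has norm at most $C\|v\|$, and $\sum_j\|N_j\|_F^2\le C\|v\|^2$. Hence
\[
0\le(m-1)\,v^TS(e)v+CK\|v\|^2 .
\]
Summing over the columns of $E$ and using \eqref{eq:E}, we get $(m-1)\av{e^2}\le C\av{e^2}$. For $m>C+1$ this forces $e=0$, and then $WW^T=Z^*$ by \eqref{eq:iso}.

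\subsubsection{Below the threshold}
The first assertion is Proposition~\ref{prop:down}(2). For the second, we need two properties that hold for almost every $X$.

First, $H\mapsto(x_i^THx_i)_i$ is injective on $\T$. Indeed $n\ge\dim\T$, and each new sample almost surely reduces the dimension of a non-trivial kernel.

Second, call $\Theta\in\R^{d\times(m-r)}$ \emph{flat} if $\Theta\ne0$, $P^*\Theta=0$, and $x_i^T(H+\Theta\Theta^T)x_i=0$ for some $H\in\T$ and all $i$. Then
\begin{equation}\label{eq:sard}
\Theta\text{ flat},\quad S(\lambda)P^*=0,\quad S(\lambda)\Theta=0\qquad\Longrightarrow\qquad\lambda=0 .
\end{equation}
To see this, consider $(X,H,\Theta)\mapsto(x_i^T(H+\Theta\Theta^T)x_i)_i$, for $\Theta\neq0$ and samples in general position with all $g_i\ne0$. Let $I=\{i:(H+\Theta\Theta^T)x_i=0\}$. The samples in $I$ lie in a proper subspace, so they are linearly independent, and the derivative in $H$ is onto the coordinates in $I$. For $i\notin I$, the derivative in $x_i$ is onto coordinate $i$ and affects no other. The map is thus a submersion. By Sard's theorem, for almost every $X$, zero is a regular value of the map in $(H,\Theta)$. This is \eqref{eq:sard}.

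Fix $X$ with these two properties and that of Proposition~\ref{prop:down}(1). Choose $m_0$ so that $cd(m_0-r)>n+1$, with $c$ from that proposition. From now on, constants may depend on $X$ and $m$.

\paragraph{Reduction to a center manifold.}
Write $S=S(e)$ and $Z=WW^T$, so that $\dot Z=-SZ-ZS$. Use blocks adapted to $(P^*,P^\perp)$. Near $Z^*$, let $H$ be the projection of $Z-Z^*$ on $\T$, and write the Schur complement as $Z_{22}-Z_{21}Z_{11}^{-1}Z_{12}=UU^T$, where $U$ has $m-r$ columns. Differentiating, we see that the evolution of $Z$ is induced by the analytic system
\[
\dot H=-P_\T(SZ+ZS),\qquad\dot U=-(S_{22}-Z_{21}Z_{11}^{-1}S_{12})U ,
\]
where $P_\T$ projects on $\T$. Locally, we can take for $U$ the lower block of $W$ times an orthonormal basis of the kernel of its upper block. Then $W\mapsto(H,U)$ is a submersion. Null sets pull back to null sets under submersions and under the flow at integer times. It therefore suffices to show that the points whose orbit stays near $(H,U)=0$ and converges to it form a null set.

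At the origin, the linear part of the system is zero in $U$. In $H$ it is minus the product of two positive definite operators on $\T$, namely $H\mapsto HZ^*+Z^*H$ and the Gram operator of the measurements. It is therefore stable in $H$. By the center manifold reduction theorem \citep[Chapter~5]{shilnikov}, there is a locally invariant manifold $H=h(U)=O(\|U\|_F^2)$, of any prescribed finite smoothness. There is also a $C^1$ submersion onto it that fixes the origin and maps orbits to orbits. We may thus work on this manifold.

Define the homogeneous quartic polynomial
\[
f(U)=\min_{H\in\T}\frac1{4n}\sum_i\big(x_i^T(H+UU^T)x_i\big)^2 ,
\]
and let $\lambda(U)$ be the vector of optimal residuals. Then $S(\lambda(U))P^*=0$ and $\nabla f(U)=S(\lambda(U))U$. Write $U=\varrho\Theta$ with $\|\Theta\|_F=1$. Invariance gives $\dot H=O(\varrho^4)$, hence $P_\T S=O(\varrho^4)$. It follows that $e=\lambda(U)+O(\varrho^4)$ and $\dot U=-\nabla f(U)+O(\varrho^5)$. After dividing the vector field by $\varrho^2$,
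\begin{equation}\label{eq:polar}
\Theta'=-\nabla_{\mathbb S}f(\Theta)+O(\varrho^2),\qquad\varrho'=-\varrho\big(4f(\Theta)+O(\varrho^2)\big),
\end{equation}
where $\nabla_{\mathbb S}$ is the gradient on the sphere. This system extends as a $C^1$ system across $\varrho=0$. Consider an orbit with $\varrho>0$ and $\varrho\to0$.

\paragraph{The orbit avoids flat directions.}
Suppose that $\Theta$ tends to a zero of $f$ along a sequence of times. Represent the corresponding points by $W=(F,U)$, where $F$ tends to a fixed $d\times r$ factor of $Z^*$. By \eqref{eq:sard}, we have $\|S(\lambda)W'\|_F\ge c\varrho\|\lambda\|$ for all $\lambda$ and all $W'$ within distance $c\varrho$ of $W$. Thus $\|\nabla\L_n\|_F\ge c\varrho\sqrt{\L_n}$ in this ball, while $\sqrt{\L_n(W)}=o(\varrho^2)$. The gradient flow from $W$ then has total length $o(\varrho)$. Its limit satisfies $P^\perp W_\infty\ne0$, a contradiction.

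\paragraph{The orbit converges to an unstable equilibrium.}
We now know that $\liminf f(\Theta)>0$, so $\varrho$ decays exponentially in \eqref{eq:polar}. The analytic function $f(\Theta)+\varrho^2$ eventually decreases at a rate at least $c(\|\nabla_{\mathbb S}f\|_F^2+\varrho^2)$, while the speed is at most $C(\|\nabla_{\mathbb S}f\|_F+\varrho)$. By the \L ojasiewicz theorem under this angle condition \citep{absil}, $\Theta$ converges to a critical point $\Theta_\infty$ of $f$ on the sphere, with $f(\Theta_\infty)>0$.

Apply Proposition~\ref{prop:down}(1) to $\lambda=\lambda(\Theta_\infty)\ne0$. The matrices $E$ whose $m-r$ columns lie in the negative eigenspace of $S(\lambda)$ satisfy $P^*E=0$, and they form a space of dimension larger than $n+1$. So one of them is non-zero, is orthogonal to $\Theta_\infty$, and satisfies $x_i^T\Theta_\infty E^Tx_i=0$ for all $i$. For this $E$,
\[
f(\Theta_\infty+uE)\le f(\Theta_\infty)+\frac{u^2}2\tr(E^TS(\lambda)E)+O(u^4),
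\]
and projecting back to the sphere only decreases $f$. Hence $(\Theta_\infty,0)$ is an equilibrium of \eqref{eq:polar} with a positive eigenvalue. The orbits that converge to such equilibria form a null set, and so does $\{\varrho=0\}$. This completes the proof.

\section{Proofs of the Technical Lemmas}
\subsection{Proof of Lemma~\ref{lem:stab}}\label{app:stab}
Put $\theta=1-1/\delta_r$ and $z=\beta\theta/r$. Multiplying \eqref{eq:cubic} by $\rho$ and averaging gives $\alpha=1-z$. Differentiating \eqref{eq:cubic} gives
\begin{equation}\label{eq:der}
\kappa=\frac{\rho^2}{\rho^2+2\beta\tau^3},\qquad\partial_b\tau=-\frac{\tau^2\kappa}\rho=-\frac\tau{p+2\eta},\qquad\partial_b^2\tau=\frac{2\tau b}{(p+2\eta)^3}=\frac{\kappa(1-\kappa)(3\kappa-1)}{2\beta}.
\end{equation}
By Gaussian integration by parts, $\E[(1-\tau)(\xi+\gamma\rho)^2]-1/\delta_r=-\sigma^2L+2\gamma\sigma M-\gamma^2N$, where
\[
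L=\E\,\partial_b^2\tau,\qquad M=\E\tau^2\kappa,\qquad N=\E\rho^2(\tau-1)=\E\frac{\rho^2(1-\tau)^2}\tau>0 .
\]
The last equality uses $\E[\rho^2/\tau]=r$. Taking $\gamma=\sigma M/N$, it suffices to prove that $NL\le M^2$.

\paragraph{Bounds on $N$, $M$ and $z$.}
Since $\E(\tau-\frac12)^2=\frac14$, Cauchy--Schwarz gives $N\le\frac12(\sqrt{r^2+2r}-r)$. Thus $N<0.367$ for $r=1$, and $N<1/2$ for all $r$.

By \eqref{eq:der} and \eqref{eq:self}, $\E[\rho^2/(\tau\kappa)]=r(1+2z)$. The Cauchy--Schwarz and H\"older inequalities give
\[
r(1+2z)M\ge(\E\rho\sqrt\tau)^2\ge\frac{(\E\rho^{4/3})^3}{\E[\rho^2/\tau]},\qquad r(1+2z)\E\kappa\ge\Big(\E\frac\rho{\sqrt\tau}\Big)^2\ge\frac{(\E\rho^{2/3})^3}{\E\tau}.
\]
For $s\in(0,1)$, the moment $\E(\rho^2/r)^s$ increases with $r$, by Jensen's inequality. The first bound therefore yields
\begin{equation}\label{eq:M}
(1+2z)M\ge\frac{4\,\Gamma(7/6)^3}{\pi^{3/2}}>0.573,\qquad\text{so that}\qquad(1+2z)^2M^2>0.328 .
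\end{equation}
The second bound reads $(1+2z)\,r\theta(1-\theta)\ge(\E(\rho^2/r)^{1/3})^3$. For $r=1$ the right side exceeds $0.51$, and $\theta(1-\theta)\le1/4$. For $r\ge2$ it exceeds $0.71$, and $r\theta(1-\theta)<1/2$ by \eqref{eq:half}. In both cases $z>1/5$.

\paragraph{The case $z\le4$.}
Since $(1-\kappa)(3\kappa-1)\le1/3$, we have $L\le\E\kappa/(6\beta)=\theta(1-\theta)/(6z)$. Moreover $\theta(1-\theta)N\le3/32$: for $r=1$ use $N<0.367$, and for $r\ge2$ use $1-\theta<1/4$. On $[1/5,4]$ we obtain
\[
(1+2z)^2NL\le\frac{(1+2z)^2}{64z}\le\frac{81}{256}<0.328 .
\]

\paragraph{The case $z\ge4$.}
Here $\alpha<0$. Let $x=|\alpha|/\sigma$, and write $\sigma L=-\E[\xi|\partial_b\tau|]$. When $|\xi|\le x\rho$ we have $b\le0$, so $|\partial_b\tau|$ increases with $\xi$ by \eqref{eq:der}. By symmetry this region contributes negatively, and so does the region $\xi>x\rho$. When $\xi<-x\rho$, we have $\eta\ge|b|=\sigma(|\xi|+x\rho)$ and $|\partial_b\tau|\le\tau/(2\eta)=\frac12\sqrt{\rho/(\beta\eta)}$.

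The density of $\rho$ is at most $\sqrt{2/\pi}$. Indeed its maximum is $\sqrt2\,u^ue^{-u}/\Gamma(u+\frac12)$ with $u=(r-1)/2$, and this decreases in $u$. Substituting $\rho=y|\xi|/x$, we get
\[
\sigma L\le\frac{1}{2x\sqrt{\beta\sigma x}}\cdot\sqrt{\frac2\pi}\cdot\frac12\int_0^1\sqrt{\frac y{1+y}}\,\mathrm dy ,\qquad\text{hence}\qquad L\le\frac{0.107}{\sqrt\beta\,|\alpha|^{3/2}} .
\]
Using $\beta\ge rz$, $|\alpha|=z-1$ and $N<0.367\sqrt r$,
\[
(1+2z)^2NL\le0.0393\,\frac{(2+1/z)^2}{(1-1/z)^{3/2}}\le0.0393\times7.8<0.328 .
\]
In both cases, \eqref{eq:M} gives $NL<M^2$.

\subsection{Proof of Lemma~\ref{lem:gordon}}\label{app:gordon}
We have $\|\tilde A\|\le C\sqrt n$ w.h.p. By homogeneity and a finite net, we may therefore fix $h$, $D$ and $\|v\|=s$. Gordon's inequality, in the form given by \citet{toh}, states that for compact index sets and continuous $\Psi$,
\[
\P\Big(\min_{v,u}\max_{a}\ a^T\tilde Av+\Psi<t\Big)\le2\,\P\Big(\min_{v,u}\max_a\ \|v\|\,a\cdot\xi_1+\|a\|\,v\cdot\xi_2+\Psi\le t\Big),
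\]
where $\xi_1\in\R^n$ and $\xi_2\in\R^d$ are independent standard Gaussian vectors. Take $\Psi=\av{\lambda(h+D+u)^2}-a\cdot u$, with $u$ and $a$ in balls of $\mathcal U^\perp$. The first ball has radius $Cs\sqrt n$, and we let the radius of the second tend to infinity.

On the left this enforces $u=\Pi\tilde Av$. On the right it enforces $u=s\Pi\xi_1+D'$, with $D'\perp\mathcal U$ and $\|D'\|\le s\|\xi_2\|$. For such $u$, inequality \eqref{eq:square} and the orthogonality of $D$ and $D'$ give
\[
\av{\lambda(h+D+u)^2}\ge\av{T(h+s\Pi\xi_1)^2}-\av{D^2}-s^2\|\xi_2\|^2/n .
\]
The law of large numbers concludes.

\subsection{Proof of Lemma~\ref{lem:index}}\label{app:index}
\paragraph{A uniform spectral law.}
Suppose that the empirical law of a deterministic $\lambda\in\R^n$ converges weakly to that of a real random variable $\Lambda$. Then the spectral measure of $B=X^T\mathrm{diag}(\lambda)X/d$ converges to a law $\nu$ whose Stieltjes transform $\chi$ satisfies
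\begin{equation}\label{eq:mp}
z=-\frac1{\chi(z)}+\delta\,\E\frac\Lambda{1+\chi(z)\Lambda},\qquad\mathrm{Im}\,z>0
\end{equation}
\citep{silverstein}. We claim that, for $X$ in a sequence of sets of probability tending to one, this remains true along any subsequence when $\lambda$ depends on $X$.

Setting to zero the entries with $|\lambda_i|>K$ changes $B$ by a matrix of small relative rank. Rounding the others to a fine grid changes $B$ little in norm. Only $e^{O(n)}$ vectors remain. For each of them and each Lipschitz $\varphi$, the map $X\mapsto\tr\varphi(B)/d$ is $O(1/d)$-Lipschitz on $\{\|X\|\le C\sqrt n\}$. A Lipschitz extension of it deviates from its mean by a fixed amount with probability $e^{-\Omega(d^2)}$. A union bound and a diagonal argument over $K$, the grid and $\varphi$ prove the claim.

\paragraph{A consequence of positivity.}
Suppose that $\nu$ is supported on $[0,\infty)$. Taking imaginary parts in \eqref{eq:mp} gives $\delta\,\E|\chi\Lambda/(1+\chi\Lambda)|^2\le1$. By Fatou's lemma and uniform integrability, this bound and \eqref{eq:mp} extend to real $z<0$. On $(-\infty,z)$ the function $\chi$ takes every value in $(0,\chi(z))$. Integrating the bound over these values shows that $1+\chi(z)\Lambda>0$ almost surely.

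Let $\tau'$ satisfy $\delta\,\E(1-\tau')^2\le1$, with $\Lambda\tau'^2$ integrable. Equations \eqref{eq:mp} and \eqref{eq:square} give $1+z\chi\le1+\delta\chi\,\E\Lambda\tau'^2$. Letting $z\uparrow0$, we obtain
\begin{equation}\label{eq:pos}
\E\Lambda\tau'^2\ge0 .
\end{equation}

\paragraph{Conclusion.}
If the lemma fails, there are counterexamples with $\epsilon\to0$, $d\to\infty$ and $X$ in the sets above. Normalize them so that $\av{e^2}=1$. Along a subsequence, the empirical law of $(a_i,b_i,e_i)$ converges to that of some $(\mathsf a,\mathsf b,\mathsf e)$. Uniform integrability gives $\E|\mathsf e|\ge c_0$ and $\E\,\mathsf{eb}\le0$. The law $\nu$ associated with $\Lambda=\mathsf e/\mathsf a$ has no mass on $(-\infty,0)$.

Take $\tau'=k\sqrt{\mathsf{ab}}\,(1-u\,\mathrm{sign}\,\mathsf e)$, with $k=\E\sqrt{\mathsf{ab}}/\E\,\mathsf{ab}$. By assumption, $\delta\,\E(1-\tau')^2<1$ for small $u>0$. However,
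\[
\E\Lambda\tau'^2=k^2\big((1+u^2)\,\E\,\mathsf{eb}-2u\,\E|\mathsf e|\mathsf b\big)<0,
\]
which contradicts \eqref{eq:pos}.

\end{document}
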